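\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{prob}{Problem}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\AT}{\mathrm{AT}}
\newcommand{\Pois}{\mathrm{Pois}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Frogs on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cover time of the frog model on an arbitrary connected graph $G$ with $n$ vertices and bounded degree. We show that at every positive density of particles, with high probability all vertices are visited by time $\diam(G)\exp(C\sqrt{\log n})$. A bound of this form was proved by Hermon for $d$-ary trees, in answer to a question of Benjamini. The bound is optimal up to the value of $C$, even among graphs whose diameter is any prescribed power $n^{\alpha}$, $0<\alpha<1$. The factor multiplying the diameter improves to a power of $\log n$ on vertex-transitive graphs, and to a constant on graphs of uniformly polynomial growth. The upper bounds rest on a comparison between the frog model at an arbitrarily low density and an undirected random graph of large degree.
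\end{abstract}

\section{Introduction and results}

The \emph{frog model} describes an infection carried by random walkers. Let $G=(V,E)$ be a connected, locally finite simple graph with at least two vertices, and fix an \emph{origin} $\oo\in V$. Each vertex $v$ initially holds $N_v$ particles. The particles at $\oo$ are active at time $0$ and all others are asleep. Active particles perform independent discrete-time simple random walks (SRWs) forever, and wake every particle at the vertices they visit.

In the most studied version the $N_v$ are i.i.d.\ $\Pois(\la)$, with one particle added at $\oo$. We write $\PP_\la$ for its law. Our upper bounds need only that, for some $p\in(0,1]$,
\begin{equation}\label{e:init}
(N_v)_{v\in V}\text{ are independent},\qquad N_\oo\ge1,\qquad \PP[N_v\ge1]\ge p\quad\text{for all }v.
\end{equation}
This includes $\PP_\la$, with $p=1-e^{-\la}$, as well as the model with one particle per vertex.

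Let $\AT(y)$ be the first time at which an active particle is at $y$. For finite $G$ the \emph{cover time} is $\CT(G):=\max_y\AT(y)$. Since $\AT(y)\ge\dist(\oo,y)$, it is always at least half of the diameter.

On Euclidean lattices the infection spreads linearly and obeys a shape theorem \cite{AMP,AMPR,RS}. Trees behave very differently. Benjamini asked whether the cover time of the $d$-ary tree with $n$ vertices is $n^{o(1)}$ at every density. Hermon \cite{Hermon}, who began the systematic study of the model on finite graphs, answered this with the bound $\exp(C\sqrt{\log n})$. Hoffman, Johnson and Junge \cite{HJJ} then showed that the cover time of this tree is at least $\exp(c\sqrt{\log n})$ at low density, while it is of order $\log n\log\log n$ at high density. These results lead to the following question.

\begin{prob}\label{o:1}
At a fixed density, how much larger than the diameter can the cover time of a bounded degree graph be? In particular, is the ratio always $n^{o(1)}$?
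\end{prob}

At low density one cannot simply push the infection along a shortest path. Most vertices are empty, and the few particles which are woken may drift away. On the infinite regular tree a given neighbor of the origin need never be visited. On a finite tree the particles collect near the leaves and the infection climbs back from there. The analysis of this climb in \cite{Hermon} uses the self-similarity of the tree at every step. As far as we know, the only earlier bound valid for all graphs is the cover time of a single walk, which is at least $n-1$.

Our main result solves Problem \ref{o:1}. It says that no graph is worse than a tree.

\begin{maintheorem}\label{thm:1}
There are absolute constants $C,c>0$ with the following property. Let $G$ have $n$ vertices and degrees at most $d$, where $d\ge2$, and assume \eqref{e:init}. Then for every $t\ge(d/p)^{C}\exp(C\sqrt{\log n})$,
\[
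\PP\bigl[\AT(y)\le t\dist(\oo,y)\text{ for all }y\in V\bigr]\ge1-\exp(-t^{c}).
\]
In particular, with probability tending to $1$ as $n\to\infty$,
\[
\tfrac12\diam(G)\le\CT(G)\le(d/p)^{C}\exp\bigl(C\sqrt{\log n}\bigr)\diam(G).
\]
\end{maintheorem}

\begin{rem}
Neither $d$ nor $p$ has to be fixed. The cover time is $n^{o(1)}\diam(G)$ whenever $d/p=n^{o(1)}$. Some power of $d/p$ is necessary, as one sees from two complete graphs joined by an edge. For $d$-ary trees with $d$ fixed we recover the cover time bound of \cite{Hermon}, up to the constant in the exponent.
\end{rem}

The slowness of a finite tree comes from the difference between its top and its bottom. The next theorem shows that this effect almost disappears when all vertices look alike. Let
\[
\Phi(G):=\min\{|\partial A|/|A|:\ 0<|A|\le n/2\},
\]
where $\partial A$ is the set of edges joining $A$ to its complement.

\begin{maintheorem}\label{thm:2}
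There are absolute constants $C,c>0$ such that, in the setup of Theorem \ref{thm:1}, for every $t\ge(dp^{-1}\log n)^C$,
\[
\PP[\CT(G)>t/\Phi(G)]\le\exp(-t^c).
\]
If $G$ is vertex-transitive, it follows that $\PP[\CT(G)>2t\diam(G)]\le\exp(-t^c)$.
\end{maintheorem}

Theorem \ref{thm:1} makes no assumption on the geometry, so it can be applied to balls inside a larger graph. This gives linear spread from an upper bound on the volume alone.

\begin{maintheorem}\label{thm:3}
There are absolute constants $c_0,c>0$ with the following property. Let $G$ be finite or infinite, assume \eqref{e:init}, and suppose that for some $K$
\begin{equation}\label{e:growth}
|B(x,r)|\le K\exp(c_0\log^2r)\qquad\text{for all }x\in V,\ r\ge1.
\end{equation}
Then there is $M=M(K,p)$ such that for all integers $r\ge1$,
\[
\PP\Bigl[\max_{y\in B(\oo,r)}\AT(y)>Mr\Bigr]\le M\exp(-r^c).
\]
\end{maintheorem}

Thus finite graphs satisfying \eqref{e:growth} are covered in time of the order of their diameter. On infinite ones, a.s.\ the visited set eventually contains a linearly growing ball. Examples include Cayley graphs of nilpotent groups and all connected subgraphs of $\Z^m$ with their intrinsic metric, however subdiffusive the walk on them may be. If only balls around the origin are controlled, we still get the growth exponent.

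\begin{cor}\label{cor:exponent}
Let $G$ be infinite and assume \eqref{e:init}. If $\log|B(\oo,r)|=o(\log^2r)$ and the maximal degree in $B(\oo,r)$ is $r^{o(1)}$, then a.s.\ $\AT(y)=\dist(\oo,y)^{1+o(1)}$ as $\dist(\oo,y)\to\infty$.
\end{cor}

By \cite{HJJ}, Theorem \ref{thm:1} is sharp, up to the value of $C$, for graphs of logarithmic diameter. One might hope that for larger diameters the term $\exp(C\sqrt{\log n})$ is only an additive correction. It is not.

\begin{maintheorem}\label{thm:lower}
For every $\la>0$ and $\alpha\in(0,1)$ there are $c>0$ and trees $G_i$ of uniformly bounded degree, with $n_i\to\infty$ vertices and $\diam(G_i)\asymp n_i^\alpha$, such that for a suitable origin
\[
\lim_{i\to\infty}\PP_\la\Bigl[\CT(G_i)\ge\exp\bigl(c\sqrt{\log n_i}\bigr)\diam(G_i)\Bigr]=1.
\]
\end{maintheorem}

\subsection{Organization of the paper}
In \S\ref{s:construction} we construct the model and recall a comparison principle. In \S\ref{s:key} we reduce upper bounds on activation times to bounds on distances in an undirected random graph. Theorems \ref{thm:1}--\ref{thm:3} are proved in \S\ref{s:thm1}--\ref{s:thm3}, and Theorem \ref{thm:lower} in \S\ref{s:lower}. Two lemmas about a single random walk are proved in the appendix.

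\subsection{Related work and further questions}
The other parameter studied in \cite{Hermon} is the susceptibility, the shortest lifetime which allows the particles to visit every vertex. Benjamini, Fontes, Hermon and Machado \cite{BFHM} analyze it on tori and expanders. For phase transitions on general classes of infinite graphs see Michelen and Rosenberg \cite{MR} and Angel, de la Riva, Hermon and Shi \cite{ARHS}.

Several of our tools are borrowed. The comparison between initial distributions in Lemma \ref{lem:pgf} is due to Johnson and Junge \cite{JJ}. The equivalence of directed and undirected percolation, seen from one vertex, is classical (see \cite{McD}). The scheme of \S\ref{s:thm1}, which multiplies volumes by a large factor at the price of a constant factor in the radius, resembles the superclustering used to build spanners \cite{EP}. Theorem \ref{thm:2} uses Karger's approach to cuts in random subgraphs \cite{Karger,KS}. The recursion behind Theorem \ref{thm:lower} follows the idea of the lower bound in \cite{HJJ}.

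We leave two questions open.

\begin{prob}
For fixed $d$ and $p$, is the cover time of a vertex-transitive graph always of the order of its diameter?
\end{prob}

\begin{prob}
Does the infection spread linearly, at every density, on every graph with $\sup_x\log|B(x,r)|=o(r)$?
\end{prob}

\subsection{Notation}
We write $\dist$ for the graph distance in $G$ and $B(x,r)$ for its closed balls. The law of a single SRW $(X_u)_{u\ge0}$ started from $x$ is $\Pr_x$, with expectation $\E_x$. Logarithms are natural. We write $f\asymp g$ if $f/g$ is bounded away from $0$ and $\infty$.

\section{A formal construction of the model}\label{s:construction}

For each $v\in V$ let $S^{v,1},S^{v,2},\ldots$ be SRWs started from $v$. All of these walks are independent of each other and of $(N_v)_{v\in V}$. Define
\[
\tau(x,y):=\inf\{j\ge0:\ S^{x,i}_j=y\text{ for some }i\le N_x\},
\]
\begin{equation}\label{e:T}
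T(x,y):=\inf\{\tau(x_0,x_1)+\cdots+\tau(x_{m-1},x_m):\ m\ge0,\ x_0=x,\ x_m=y\}.
\end{equation}
Then $\AT(y)=T(\oo,y)$, and $T$ satisfies the triangle inequality. For an integer $R\ge1$, the events $\{T(x,y)\le R\}$, $y\in V$, depend only on the particles starting in $B(x,R)$. Their joint law does not change if $G$ is replaced by the subgraph induced on $B(x,R)$.

\begin{lem}[\cite{JJ}]\label{lem:pgf}
Let $G$ be finite. Consider two models, with independent particle numbers $(N_v)$ and $(N'_v)$ respectively, such that $\E[z^{N_v}]\le\E[z^{N'_v}]$ for all $v\in V$ and $z\in[0,1]$. Then for all $y$ and $t$,
\[
\PP[\AT(y)>t]\le\PP'[\AT(y)>t].
\]
\end{lem}

\begin{proof}
Changing one vertex at a time, we may assume that the laws differ only at $v$. Condition on the particles at all other vertices. The vertices in \eqref{e:T} may be taken distinct, so an optimal sequence uses at most one particle from $v$. Hence either $\AT(y)\le t$ without these particles, or there is a set $\Omega$ of walks such that $\AT(y)\le t$ exactly when one of them follows a walk in $\Omega$. In the second case the conditional probability of $\{\AT(y)>t\}$ is $\E[z^{N_v}]$, with $z=1-\Pr_v[\Omega]$.
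\end{proof}

\section{Key auxiliary results: reduction to an undirected graph}\label{s:key}

Throughout \S\ref{s:key}--\ref{s:thm2} we work in the setup of Theorem \ref{thm:1}, and $k$ is an integer with
\begin{equation}\label{e:k}
k\ge\max\{k_*,\ (d/p)^8,\ \log^2n\},
\end{equation}
where $k_*$ is a sufficiently large absolute constant. In particular $n\le e^{\sqrt k}$. We set
\[
q:=k^{-11}\qquad\text{and}\qquad s:=k^{24}.
\]
No exponent is optimized.

The first step is to gather the particles into rare large groups. In the \emph{hub model}, each $v\ne\oo$ is independently a \emph{hub} with probability $k^{-2}$. A hub $a$ holds $\Pois(k\deg(a))$ particles, the origin holds one particle, and the other vertices are empty. If $N_v'$ denotes these numbers, then for $v\ne\oo$ and $u\in[0,1]$,
\[
\E[(1-u)^{N_v}]\le1-pu\le1-\frac{du}{k}\le1-k^{-2}\bigl(1-e^{-k\deg(v)u}\bigr)=\E[(1-u)^{N'_v}].
\]
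The corresponding inequality at $\oo$ holds because $N_\oo\ge1$. By Lemma \ref{lem:pgf}, it is enough to bound the activation time of each fixed vertex in the hub model.

\begin{defn}
A set $H\subseteq V$ is \emph{dense} if, from every starting vertex, SRW visits $H$ before time $k^{11}$ with probability at least $1/2$.
\end{defn}

\begin{lem}\label{lem:dense}
If $n>k^3$, the set of hubs is dense with probability at least $1-4ne^{-k}$. If $n\le k^3$, a single SRW visits all vertices by time $k^{12}$ with probability at least $1-e^{-k}$.
\end{lem}

Fix a dense set $H$, whose elements we call hubs. The \emph{stopped walk} is a SRW which, at each time $u\ge0$ with $X_u\in H$, is independently stopped with probability $q$. Let $U$ be the time at which it stops. Define
\[
\nu_x(a):=\Pr_x[X_U=a],\qquad J(a,b):=\deg(a)\,\nu_a(b)\qquad(x\in V,\ a,b\in H),
\]
and write $J(A,B):=\sum_{a\in A,b\in B}J(a,b)$. By the Markov property, given $\{U\ge u\}$ and $X_0,\ldots,X_u$, the law of $X_U$ is $\nu_{X_u}$.

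\begin{lem}\label{lem:walk}
For every dense $H$ the following hold.
\begin{itemize}
\item[(i)] $\Pr_x[U\ge js]\le\exp(-jk^2/2)$ for all $x\in V$ and integers $j\ge1$.
\item[(ii)] If $x$ and $x'$ are neighbors, then $\nu_{x'}\le2d\,\nu_x$.
\item[(iii)] $J(a,b)=J(b,a)$.
\item[(iv)] For all $w\in V$ and $a\in H$ we have $\deg(a)\Pr_a[w\in\{X_0,\ldots,X_U\}]\ge\frac14\nu_w(a)$. Consequently,
\begin{equation}\label{e:flux}
J(A,B)\ge\tfrac14\,\nu_w(A)\,\nu_w(B)\qquad\text{for all }w\in V\text{ and }A,B\subseteq H.
\end{equation}
\item[(v)] $\sum_{x\in V}\nu_x(A)\nu_x(B)\le sJ(A,B)+nde^{-k}$ for all $A,B\subseteq H$.
\end{itemize}
\end{lem}

Both lemmas are proved in Appendix \ref{s:aux}.

Let $\Gamma$ be the random undirected multigraph on $H$ in which each pair of distinct hubs $a,b$ is joined by $\Pois(kJ(a,b))$ edges, independently. Let $\dist_\Gamma$ be its graph distance.

\begin{prop}\label{p:reduction}
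Let $\psi\ge0$ be non-decreasing. Suppose that for every dense $H$, with probability at least $1-\exp(-k^{2/3})$,
\[
\dist_\Gamma(a,b)\le\psi(\dist(a,b))\qquad\text{for all }a,b\in H.
\]
Then in the original frog model, with probability at least $1-e^{-\sqrt k}$,
\begin{equation}\label{e:reduction}
\AT(y)\le s\bigl(2+\psi(\dist(\oo,y)+2s)\bigr)\qquad\text{for all }y\in V.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:dense} we may assume $n>k^3$. Fix $y$, consider the hub model, and condition on the set of hubs being a given dense set $H$. Use auxiliary coins to mark a stopping time $U$ on the walk of each particle. Draw an arc from $a$ to $b\ne a$ if some particle from $a$ has $X_U=b$. By Poisson thinning the arcs are independent, and each is present with probability $1-e^{-kJ(a,b)}$.

For a fixed hub $a$, the family of directed distances from $a$ has the same law as $(\dist_\Gamma(a,b))_{b\in H}$. Indeed, explore either graph breadth first. If $A$ is the last sphere found, then each hub $b$ not yet reached belongs to the next sphere independently, with probability $1-e^{-kJ(A,b)}$.

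Consider the following four events.
\begin{itemize}
\item[(a)] The particle from $\oo$ visits a hub by time $s$. Call the first such hub $a$.
\item[(b)] The directed distance from $a$ to every hub $b$ is at most $\psi(\dist(a,b))$.
\item[(c)] Every particle starting at a hub has $U\le s$.
\item[(d)] Some particle starting at a hub visits $y$ by its time $U$.
\end{itemize}
By Lemma \ref{lem:walk}(i), the probability that (a) or (c) fails is at most $(1+nkd)e^{-k^2/2}$. The hub $a$ is independent of the arcs, so given (a), the event (b) fails with probability at most $\exp(-k^{2/3})$. By Lemma \ref{lem:walk}(iv), the number of particles as in (d) is Poisson with mean at least $k/4$.

Suppose that all four events occur, and let $b$ be the starting point of a particle as in (d). Then $\dist(a,b)\le\dist(\oo,y)+2s$, and
\[
\AT(y)\le T(\oo,a)+T(a,b)+T(b,y)\le s+s\,\psi(\dist(a,b))+s.
\]
Hence the bound \eqref{e:reduction} for this $y$ fails in the hub model with probability at most $\exp(-k^{2/3})+e^{-k/5}$. By Lemma \ref{lem:pgf} the same is true in the original model. We finish with a union bound over the $n\le e^{\sqrt k}$ choices of $y$.
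\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{s:thm1}

Let
\[
D:=\lceil\sqrt{\log n}\,\rceil\qquad\text{and}\qquad L:=3^D,\qquad\text{so that}\quad L^D>n.
\]

\begin{prop}\label{p:main}
Assume \eqref{e:k} and $k\ge(dL)^{24}$. For every dense $H$, with probability at least $1-\exp(-k^{2/3})$,
\[
\dist_\Gamma(a,b)\le4^D\dist(a,b)\qquad\text{for all }a,b\in H.
\]
\end{prop}

We first deduce the theorem. Take $k:=\lfloor t^{1/60}\rfloor$, which satisfies the assumptions of Proposition \ref{p:main} if $C$ is large. By Proposition \ref{p:reduction}, with probability at least $1-e^{-\sqrt k}$ every $y\ne\oo$ satisfies
\[
\AT(y)\le s\bigl(2+4^D(\dist(\oo,y)+2s)\bigr)\le5\cdot4^Ds^2\dist(\oo,y)\le k^{50}\dist(\oo,y).
\]
This proves Theorem \ref{thm:1}. The rest of the section proves Proposition \ref{p:main}.

\subsection{Definitions and proof strategy}
We want to show that for every $x$, nearly all of $\nu_x$ sits on a set of small diameter in $\Gamma$. By Lemma \ref{lem:walk}(ii), the sets belonging to neighboring vertices then intersect, and we can chain them along a shortest path of $G$.

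Suppose instead that $\nu_x$ is spread over many balls of $\Gamma$. Follow the stopped walk from $x$ to the first vertex $w$ for which the ball around its final position has a noticeable share of $\nu_w$. We will see that a noticeable part of $\nu_w$ is usually still spread out. By \eqref{e:flux}, fresh edges then join this ball to $L$ disjoint balls. So the volume is multiplied by $L$ while the radius is multiplied by about $4$. This cannot happen $D$ times.

Set
\[
\eps:=\frac1{8dL},\qquad\delta:=\frac{\eps}{4dL},\qquad\eps_i:=3^i\eps,\qquad r_0:=0,\quad r_{i+1}:=4r_i+1.
\]
Write $\Gamma$ as a union of $D+1$ independent \emph{layers}, each defined like $\Gamma$ with $k$ replaced by $k_0:=k/(D+1)$. Our assumptions on $k$ give
\begin{equation}\label{e:k0}
\frac{k_0\delta\eps}{8L}\ \ge\ \frac{k_0\delta^2}{4}=\frac{k}{4096(D+1)(dL)^4}\ \ge\ k^{3/4}.
\end{equation}
Let $\rho_i$ be the graph distance in the union of the first $i$ layers. It may take the value $\infty$. A hub $a$ is \emph{$i$-large} if at least $L^i$ hubs $b$ satisfy $\rho_i(a,b)\le r_i$, and \emph{$i$-small} otherwise. We prove the following by induction, up to a small probability of failure at each step.

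\begin{itemize}
\item[$(\mathrm P_i)$] For every $x\in V$ there is a set $S_i(x)\subseteq H$, possibly empty and of $\rho_i$-diameter at most $r_i$, such that the $i$-small hubs outside $S_i(x)$ have $\nu_x$-mass at most $\eps_i$.
\end{itemize}
Every hub is $0$-large, so $(\mathrm P_0)$ holds.

\subsection{The recursion step}
Let $0\le i<D$. Condition on the first $i$ layers and assume that $(\mathrm P_i)$ holds. For a hub $a$ let
\[
\mathcal N(a):=\{b\in H:\ \rho_i(a,b)\le2r_i\}.
\]

\begin{defn}
Let $w\in V$. A hub $a$ is \emph{heavy at $w$} if $\nu_w(\mathcal N(a))\ge\delta$, and \emph{light at $w$} if $\nu_w(\mathcal N(a))\le2d\delta$. It may be both. The vertex $w$ is \emph{diffuse} if the hubs which are light at $w$ have $\nu_w$-mass at least $3\eps_i$. A hub $a$ is \emph{exposed} if there is a diffuse vertex $w$ such that either $a$ is heavy at $w$ or $a=w$.
\end{defn}

By Lemma \ref{lem:walk}(ii), a hub which is not heavy at $w$ is light at $w$ and at all neighbors of $w$. The next lemma is the heart of the proof. It does not involve the randomness of the remaining layers.

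\begin{lem}\label{lem:stop}
For every $x\in V$, the hubs which are neither heavy at $x$ nor exposed have $\nu_x$-mass at most $3\eps_i$.
\end{lem}

\begin{proof}
Run the stopped walk from $x$ and put $Y:=X_U$. For $0\le u\le U$, let $\mathcal L_u$ be the set of hubs which are heavy at none of $X_0,\ldots,X_{\max\{u-1,0\}}$. These sets are non-increasing in $u$, and every hub in $\mathcal L_u$ is light at $X_u$. Let
\[
\sigma:=\inf\{u\le U:\ \nu_{X_u}(\mathcal L_u)<3\eps_i\}.
\]
Applying the Markov property on each event $\{\sigma=u\}$ gives
\begin{equation}\label{e:sigma}
\Pr_x[\sigma\le U,\ Y\in\mathcal L_\sigma]=\E_x\bigl[1_{\{\sigma\le U\}}\,\nu_{X_\sigma}(\mathcal L_\sigma)\bigr]\le3\eps_i.
\end{equation}

Suppose that $Y$ is neither heavy at $x$ nor exposed. Then $Y\in\mathcal L_0$, and we let $u\le U$ be the last time at which $Y\in\mathcal L_u$. If $u<U$ then $Y$ is heavy at $X_u$, and if $u=U$ then $Y=X_u$. In both cases $X_u$ is not diffuse, since $Y$ is not exposed. Hence $\nu_{X_u}(\mathcal L_u)<3\eps_i$. It follows that $\sigma\le u$ and $Y\in\mathcal L_u\subseteq\mathcal L_\sigma$, so the event in \eqref{e:sigma} occurs.
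\end{proof}

We now reveal layer $i+1$.

\begin{lem}\label{lem:grow}
Each exposed hub is $(i+1)$-large with probability at least $1-L\exp(-k^{3/4})$.
\end{lem}

\begin{proof}
Let $a$ be exposed, and let $w$ be a diffuse vertex as in the definition. Then
\begin{equation}\label{e:out}
J(\mathcal N(a),B)\ge\frac\delta4\,\nu_w(B)\qquad\text{for all }B\subseteq H.
\end{equation}
If $a$ is heavy at $w$, this is \eqref{e:flux}. If $a=w$, it follows from the definition of $J$.

Let $Z$ be the set of $i$-large hubs which are light at $w$. If $S_i(w)$ contains a hub $b$ which is light at $w$, then $S_i(w)\subseteq\mathcal N(b)$. So the light hubs in $S_i(w)$ have $\nu_w$-mass at most $2d\delta\le\eps_i$. By $(\mathrm P_i)$, and since $w$ is diffuse,
\[
\nu_w(Z)\ge3\eps_i-\eps_i-\eps_i\ge\eps.
\]

Split layer $i+1$ into $L$ independent parts of equal intensity. We choose hubs $b_1,\ldots,b_L\in Z$ one by one, using a new part for each. Suppose that $b_1,\ldots,b_j$ have been chosen, where $j<L$. As they are light at $w$, the set
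\[
Z':=Z\setminus\bigl(\mathcal N(b_1)\cup\cdots\cup\mathcal N(b_j)\bigr)
\]
has $\nu_w$-mass at least $\eps-2d\delta L=\eps/2$. If $Z'$ meets $\mathcal N(a)$, choose $b_{j+1}$ in the intersection. Otherwise, by \eqref{e:out} and \eqref{e:k0}, the next part contains an edge between $\mathcal N(a)$ and $Z'$ except with probability at most $\exp(-k^{3/4})$. Let $b_{j+1}$ be its endpoint in $Z'$.

If all choices succeed, then $\rho_{i+1}(a,b_j)\le2r_i+1$ for every $j$, and the $b_j$ are at mutual $\rho_i$-distance greater than $2r_i$. The $\rho_i$-balls of radius $r_i$ around them are therefore disjoint. (This is where we need the graph to be undirected.) Each ball has at least $L^i$ hubs, all within $\rho_{i+1}$-distance $3r_i+1\le r_{i+1}$ of $a$.
\end{proof}

\begin{lem}\label{lem:merge}
If $a$ and $b$ are both heavy at $x$, then $\rho_{i+1}(a,b)\le r_{i+1}$ with probability at least $1-\exp(-k^{3/4})$.
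\end{lem}

\begin{proof}
This is clear if $\mathcal N(a)$ and $\mathcal N(b)$ intersect. Otherwise, by \eqref{e:flux}, the number of edges of layer $i+1$ between them is Poisson with mean at least $k_0\delta^2/4\ge k^{3/4}$.
\end{proof}

Let $S_{i+1}(x)$ be the set of hubs which are heavy at $x$. By Lemmas \ref{lem:grow} and \ref{lem:merge}, outside an event of probability at most $(nL+n^3)\exp(-k^{3/4})$, every exposed hub is $(i+1)$-large and every $S_{i+1}(x)$ has $\rho_{i+1}$-diameter at most $r_{i+1}$. In that case $(\mathrm P_{i+1})$ follows from Lemma \ref{lem:stop}.

\subsection{Proof of Proposition \ref{p:main}}
Suppose that $(\mathrm P_D)$ holds and write $S(x):=S_D(x)$. Since $L^D>n$, every hub is $D$-small. Therefore
\[
\nu_x(H\setminus S(x))\le\eps_D=\frac1{8d}\qquad\text{for all }x\in V.
\]
If $x'$ is a neighbor of $x$, then $\nu_x(H\setminus S(x'))\le1/4$ by Lemma \ref{lem:walk}(ii). Hence $S(x)$ and $S(x')$ intersect.

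For a hub $a$ we have $J(\{a\},S(a))\ge1/2$. So either $a\in S(a)$, or the last layer joins $a$ to $S(a)$ except with probability at most $e^{-k_0/2}$. If this succeeds for all hubs, then chaining the sets $S(x)$ along a shortest path of $G$ gives, for $a\ne b$,
\[
\dist_\Gamma(a,b)\le2+r_D(\dist(a,b)+1)\le4^D\dist(a,b),
\]
because $r_D=(4^D-1)/3$. The total probability of failure is at most
\[
\bigl(D(nL+n^3)+n\bigr)\exp(-k^{3/4})\le\exp(-k^{2/3}).
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{thm:2}}\label{s:thm2}

Take $k:=\lfloor t^{1/60}\rfloor$, which satisfies \eqref{e:k} if $C$ is large. Fix a dense $H$ and write $\Phi=\Phi(G)\le d$. We first show that the weights $J$ inherit the expansion of $G$.

\begin{lem}\label{lem:cut}
If $H$ is partitioned into non-empty sets $A$ and $A'$, then
\[
J(A,A')\ge\frac1{32d}\qquad\text{and}\qquad J(A,A')\ge\frac{\Phi}{18d^2s}\min\{|A|,|A'|\}.
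\]
\end{lem}

\begin{proof}
Write $J=J(A,A')$ and $W:=\{x\in V:\nu_x(A)\ge1/2\}$. Each hub in $A\setminus W$ contributes at least $1/2$ to $J$. By symmetry of the weights, so does each hub in $A'\cap W$. Thus
\begin{equation}\label{e:AW}
|A\setminus W|\le2J,\qquad|A'\cap W|\le2J.
\end{equation}
If $w\notin W$ has a neighbor in $W$, then by Lemma \ref{lem:walk}(ii)
\begin{equation}\label{e:bdry}
\nu_w(A)\nu_w(A')\ge\frac1{8d}.
\end{equation}
If one of the sets in \eqref{e:AW} is non-empty, then $J\ge1/2$. Otherwise $\emptyset\ne W\ne V$, so such a $w$ exists, and \eqref{e:flux} gives $J\ge1/(32d)$.

In particular $nde^{-k}\le J$. By \eqref{e:bdry} and Lemma \ref{lem:walk}(v),
\[
|\partial W|\le8d^2\sum_x\nu_x(A)\nu_x(A')\le16d^2sJ.
\]
Together with \eqref{e:AW} this yields
\[
\min\{|A|,|A'|\}\le2J+\min\{|W|,|V\setminus W|\}\le2J+16d^2sJ/\Phi\le18d^2sJ/\Phi.\qedhere
\]
\end{proof}

We may assume $|H|\ge2$. Let $\mu\ge1/(32d)$ be the smallest value of $J(A,A')$. We use the cut-counting theorem of Karger and Stein \cite{KS}: in a weighted graph with at most $n$ vertices and minimal cut $\mu>0$, for each integer $j\ge1$ there are at most $n^{2j}$ cuts of weight at most $j\mu$.

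The number of edges of $\Gamma$ between $A$ and $A'$ is Poisson with mean $kJ(A,A')$. By Chernoff's bound, the probability that it is below half of its mean for some cut is at most
\[
\sum_{j\ge1}n^{2(j+1)}e^{-kj\mu/8}\le\exp(-k^{3/4}).
\]
The probability that some hub has degree above $2kd$ in $\Gamma$ is at most $ne^{-kd/3}$.

Suppose that neither happens. Then every $A$ with $0<|A|\le|H|/2$ has at least
\[
\frac{J(A,H\setminus A)}{4d}\ge\gamma|A|,\qquad\text{where}\quad\gamma:=\frac{\Phi}{72d^3s},
\]
neighbors in $\Gamma$ outside $A$. So every ball of $\Gamma$ of radius $\lceil2\gamma^{-1}\log n\rceil$ contains more than half of $H$, and $\Gamma$ has diameter at most $k^{28}/\Phi$. Proposition \ref{p:reduction}, with $\psi$ constant, shows that with probability at least $1-e^{-\sqrt k}$,
\[
\CT(G)\le s(2+k^{28}/\Phi)\le t/\Phi.
\]
Finally, every finite connected vertex-transitive graph satisfies $\Phi(G)\ge1/(2\diam(G))$ \cite{BS}. \qed

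\section{Proof of Theorem \ref{thm:3}}\label{s:thm3}

Let $C$ be the constant of Theorem \ref{thm:1} and put $c_0:=(4C)^{-2}$. By \eqref{e:growth} all degrees are at most $K$. For every integer $R\ge R_0(K,p)$, Theorem \ref{thm:1} applies with $t=\sqrt R$ to the subgraph induced on $B(x,R)$, with origin $x$. Hence for an absolute constant $c_1\in(0,1/2)$,
\begin{equation}\label{e:local}
\PP\bigl[N_x\ge1\text{ and }T(x,z)>R\text{ for some }z\in B(x,\sqrt R)\bigr]\le\exp(-R^{c_1}).
\end{equation}

Fix $y\in B(\oo,r)$ and a shortest path $\oo=x_0,x_1,\ldots,x_m=y$. For $i<m$ let $i^+$ be the least index $j>i$ such that $N_{x_j}\ge1$ or $j=m$. Call $i$ \emph{$R$-bad} if $i^+-i>\sqrt R$, or if the event in \eqref{e:local} occurs for $x=x_i$. After increasing $R_0$, each index is $R$-bad with probability at most $2\exp(-R^{c_1})$. If $N_{x_i}\ge1$ and $i$ is not $R$-bad, then $T(x_i,x_{i^+})\le R$.

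Let $R_j:=2^jR_0$ and let $Z_j$ be the number of $R_j$-bad indices. Summing over the occupied vertices of the path, the triangle inequality gives
\begin{equation}\label{e:sum}
\AT(y)\le rR_0+\sum_{j\ge0}2R_jZ_j.
\end{equation}
By a union bound, $Z_j=0$ for all $j$ with $R_j>r^{1/10}$, except with probability $O(\exp(-r^{c_1/20}))$.

Whether $i$ is $R$-bad depends only on the particles starting in $B(x_i,R)$. As the path is a shortest one, these events are independent within each residue class modulo $2R+1$. Applying Hoeffding's inequality in each class, we get
\[
\PP\bigl[Z_j>2r\exp(-R_j^{c_1})+3R_jr^{2/3}\bigr]\le3R_j\exp(-2r^{1/3}).
\]
If none of these events occurs for $R_j\le r^{1/10}$, and the other $Z_j$ vanish, then the right side of \eqref{e:sum} is $O(r)+O(r^{2/3+1/5})=O(r)$. All implicit constants depend only on $K$ and $p$. A union bound over the at most $K\exp(c_0\log^2r)$ vertices $y$ completes the proof. \qed

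\medskip

\noindent\emph{Proof of Corollary \ref{cor:exponent}.} Fix $\beta\in(0,1)$. For all large $R$, Theorem \ref{thm:1} applies with $t=R^\beta$ to the subgraph induced on $B(\oo,R)$. By the Borel--Cantelli lemma, a.s.\ for all large $R$ the ball $B(\oo,R^{1-\beta})$ is covered by time $R$. Now let $\beta\to0$. \qed

\section{Lower bounds on the cover time}\label{s:lower}

In this section we prove Theorem \ref{thm:lower}. Let
\[
\Delta:=\lceil64(1+\la)^2\rceil\qquad\text{and}\qquad\theta:=\sqrt\Delta\ge8(1+\la).
\]
A \emph{box of height $h$} is a $\Delta$-ary tree of depth $h$ whose root is joined by an edge to an outside vertex, its \emph{base}. In the \emph{box experiment}, each vertex of the box holds $\Pois(\la)$ sleeping particles, one active particle arrives at the root at time $0$, and particles are frozen on reaching the base.

Let $f(h,t)$ be the expected number of particles frozen strictly before time $t$. Then
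\begin{equation}\label{e:crude}
f(h,1)=0\qquad\text{and}\qquad f(h,t)\le1+\la t.
\end{equation}
For the inequality, reverse paths to see that for each $u\ge1$,
\[
\sum_{z\text{ in the box}}\deg(z)\,\Pr_z[\text{the base is first hit at time }u]\le1.
\]

\subsection{A dominating branching process}
Consider a tree made of \emph{core} vertices, with boxes of height $h$ attached to some of them. We use a branching process whose individuals sit at core vertices. Each individual takes one SRW step. If it lands on a core vertex, it has $1+\Pois(\la)$ children there. If it enters a box, we run an independent box experiment. Each frozen particle then becomes a child at the base, born with a delay equal to its freezing time.

This process dominates the frog model on the core. To couple them, associate every active particle with an individual or with a box experiment. A woken particle is associated with a child of the individual which woke it, or with the box experiment of the particle which woke it, and ties are broken by a fixed rule. The frog model reads each new step, and the sleepers at each newly visited vertex, from the associated individual or experiment. No variable is read twice, so the frog model has the correct law. The particles associated with one box experiment are also active in that experiment, and are woken there no later, measuring time from the entry. So every visit to a core vertex corresponds to an individual born there no later.

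Fix $t$ with $f(h,t)\le1/4$. Call a birth \emph{slow} if it comes from a box with delay at least $t$. In both applications below, we give the core vertices weights so that a step within the core multiplies the weight by $\theta$ or by $1/\theta$, and the former has probability at most $1/\Delta$. The expected total weight of the children of an individual, excluding slow births, is then at most its own weight times
\begin{equation}\label{e:contract}
(1+\la)\Bigl(\frac\theta\Delta+\frac1\theta\Bigr)+\frac14\le\frac12.
\end{equation}

\begin{lem}\label{lem:box}
There are heights $h_i$ with $i\le h_i\le C_\la i^2$ and $f(h_i,2^i)\le1/4$ for all $i\ge0$.
\end{lem}

\begin{proof}
Take $h_0=0$. Suppose that $f(h,t)\le1/4$, and consider a box of height $h+g$. Its top $g$ levels and its base form the core, with the base absorbing. Give the vertices at depth $j$ weight $\theta^{-j}$ and the base weight $\theta$. On average we start with $1+\la$ individuals at the root.

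A line of descent which reaches the base before time $2t$ contains at most one slow birth. If it contains one, it has at least $g$ generations. By \eqref{e:crude}, an individual has on average at most $1+2\la t$ slow children with delay below $2t$. Hence \eqref{e:contract} gives
\[
f(h+g,2t)\le\frac{1+\la}{\theta}\Bigl(\sum_{j\ge1}2^{-j}+(1+2\la t)\sum_{j\ge g}j\,2^{-(j-1)}\Bigr).
\]
This is at most $1/4$ for $g=\lceil C'_\la\log(2t)\rceil$. The lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Let $h=h_i$, $t=2^i$ and $m:=\lceil\Delta^{h\alpha/(1-\alpha)}\rceil$. The tree $G_i$ is a path $\oo=x_0,\ldots,x_m$ with $\Delta$ boxes of height $h$ attached to each $x_j$. Its degrees are at most $\Delta+2$. It has $n\asymp m\Delta^h$ vertices and diameter $m+2h+2\asymp n^\alpha$. By Lemma \ref{lem:box}, $i\ge c\sqrt{\log n}$ for some $c=c(\la,\alpha)>0$.

Let $g:=\lceil2\log n\rceil$ and fix $1\le j\le m-g$. Take $x_j,\ldots,x_m$ as the core, with weight $\theta^{l-j}$ at $x_l$. Individuals which step to $x_{j-1}$ are discarded. Each jump of an active particle from $x_{j-1}$ to $x_j$ starts a new branching process, with $1+\Pois(\la)$ individuals. By \eqref{e:contract}, the probability that one of the first $n^2$ of these processes reaches $x_{j+g}$ without a slow birth is at most
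\[
n^2(1+\la)\theta^{-g}\le(1+\la)n^{-2}.
\]
With probability tending to $1$ this happens for no $j$, and the total number of particles is at most $2\la n$.

On this event, for large $i$, at most $2\la nt\le n^2$ jumps from $x_{j-1}$ to $x_j$ occur during $[\AT(x_j),\AT(x_j)+t)$. It follows that $\AT(x_{j+g})\ge\AT(x_j)+t$ for all $1\le j\le m-g$. Therefore
\[
\CT(G_i)\ge2^i\Bigl\lfloor\frac{m-1}{g}\Bigr\rfloor\ge\exp\bigl(c'\sqrt{\log n}\bigr)\diam(G_i)
\]
for large $i$. \qed

\appendix
\section{Appendix: Estimates for a single random walk}\label{s:aux}

We use three standard facts about the walk on a finite network, killed on hitting a set $F$ \cite[Chapter 2]{LP}. Let $\pi(x)$ be the total conductance at $x$, and let $\mathcal G(x,y)$ be the expected number of visits to $y$ starting from $x$. Then for $x,y\notin F$,
\begin{equation}\label{e:network}
\begin{gathered}
\pi(x)\mathcal G(x,y)=\pi(y)\mathcal G(y,x),\qquad \mathcal G(x,x)=\pi(x)\,\mathcal R(x\leftrightarrow F),\\
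\Pr_x[\text{the walk visits }y]=\mathcal G(x,y)/\mathcal G(y,y),
\end{gathered}
\end{equation}
where $\mathcal R$ is the effective resistance.

\medskip

\noindent\emph{Proof of Lemma \ref{lem:dense}.} Let $A\ne V$ have $j$ vertices. Each of them is within distance $j$ of $V\setminus A$. By \eqref{e:network}, the expected exit time from $A$ is at most $dj^2$, from any starting point. So the time $\zeta$ needed to visit $\min\{n,k^3+1\}$ distinct vertices has mean at most $dk^9\le k^{10}$, and
\[
\Pr_x[\zeta\ge k^{11}]\le1/k\le1/4\qquad\text{for all }x.
\]
If $n\le k^3$, the claim follows by making $k$ successive attempts.

If $n>k^3$, then by time $\zeta$ the walk visits at least $k^3$ vertices other than $\oo$. Averaged over the hubs, the probability that none of them is a hub is at most $(1-k^{-2})^{k^3}\le e^{-k}$. By Markov's inequality, the same probability conditioned on the set of hubs exceeds $1/4$ with probability at most $4e^{-k}$. Take a union bound over the starting point. \qed

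\medskip

\noindent\emph{Proof of Lemma \ref{lem:walk}.} Since $H$ is dense, $\Pr_x[U<k^{11}]\ge q/2$ for all $x$. By the Markov property $\Pr_x[U\ge js]\le(1-q/2)^{jk^{13}}$, which gives (i). For (ii), the walk from $x$ is not stopped at time $0$ and steps to $x'$ with probability at least $1/(2d)$.

The stopped walk is a network walk. Give the edges of $G$ unit conductance, and join each hub $a$ to a cemetery $\dagger$ by an edge of conductance $\deg(a)q/(1-q)$. Then $\pi(a)=\deg(a)/(1-q)$ for hubs, $\pi(x)=\deg(x)$ for other vertices, and
\[
\nu_x(a)=q\,\mathcal G(x,a).
\]
Thus $J(a,b)=q(1-q)\pi(a)\mathcal G(a,b)$, and (iii) follows from \eqref{e:network}.

Every $w$ is within distance $k^{11}=1/q$ of a hub, so $\mathcal R(w\leftrightarrow\dagger)\le2/q$. By \eqref{e:network},
\[
\pi(a)\Pr_a[w\in\{X_0,\ldots,X_U\}]=\frac{\pi(w)\mathcal G(w,a)}{\mathcal G(w,w)}=\frac{\nu_w(a)}{q\,\mathcal R(w\leftrightarrow\dagger)}\ge\frac{\nu_w(a)}2.
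\]
As $\pi(a)\le2\deg(a)$, this proves the first assertion of (iv). Applying the Markov property at the first visit to $w$ gives \eqref{e:flux}.

For (v), we use $\pi\ge1$, reversibility and the Markov property to write
\[
\sum_x\nu_x(A)\nu_x(B)\le\sum_{a\in A}q\,\pi(a)\sum_x\mathcal G(a,x)\nu_x(B)=\sum_{a\in A}q\,\pi(a)\,\E_a\bigl[(U+1)1_{\{X_U\in B\}}\bigr].
\]
Here $q\pi(a)\le\deg(a)$. The event $\{U<s\}$ contributes at most $sJ(A,B)$. By (i), $\E_a[(U+1)1_{\{U\ge s\}}]\le e^{-k}$, so its complement contributes at most $nde^{-k}$. \qed

\end{document}
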